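\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rmax}{\operatorname{\widetilde{max}}}

\title[Expanding solitons on canonical models]{Expanding K\"ahler--Ricci solitons on canonical models of singular K\"ahler cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{K\"ahler--Ricci soliton, K\"ahler cone, canonical model, Monge--Amp\`ere equation}
\subjclass[2020]{Primary 53E30, Secondary 53C25, 32W20, 14E30}

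\begin{document}

\begin{abstract}
We prove that every normal K\"ahler cone is the initial value of an expanding gradient K\"ahler--Ricci soliton on its canonical model. The singularities of the cone are arbitrary, and need not be isolated. The cone metric is only required to have a continuous plurisubharmonic potential. The soliton is determined by the asymptotics of its potential function, and it is complete whenever the canonical model is smooth. For smooth cone metrics with an isolated singularity and a smooth canonical model, this is a theorem of R.~Conlon, A.~Deruelle and S.~Sun.

The result holds more generally on every log terminal variety with ample canonical class which is equivariantly projective over a cone. We also show that the soliton is the blow-up limit of K\"ahler--Ricci flows whose initial potential is asymptotic to the cone potential. We then give examples, including complete solitons coming out of determinantal varieties.
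\end{abstract}

\maketitle

\section{Introduction}

The self-similar solutions of the K\"ahler--Ricci flow which start from a cone are the expanding solitons. We write $dd^c=i\partial\bar\partial$. An \emph{expanding gradient K\"ahler--Ricci soliton} consists of a K\"ahler form $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$ and a real function $f$ with
\begin{equation}\label{eq:sol}
\Ric(\omega)+\omega=dd^cf,\qquad 2V^jg_{j\bar k}=\partial_{\bar k}f,
\end{equation}
where $V=V^j\partial_j+\overline{V^j}\partial_{\bar j}$ is a real holomorphic vector field. If $\gamma_s$ is the flow of $V$, then
\begin{equation}\label{eq:flow}
\omega(t)=t\,\gamma_{-\log t}^*\,\omega,\qquad t>0,
\end{equation}
satisfies $\partial_t\omega(t)=-\Ric(\omega(t))$.

The first examples coming out of cones were obtained from ordinary differential equations by H.-D.~Cao~\cite{Cao} and by M.~Feldman, T.~Ilmanen and D.~Knopf~\cite{FIK}; see also~\cite{Li}. M.~Siepmann~\cite{Sie} used the Monge--Amp\`ere equation to treat Ricci-flat cones, and R.~Conlon and A.~Deruelle~\cite{CD} removed the Ricci-flat hypothesis. The resulting theorem, completed by Conlon, Deruelle and S.~Sun~\cite{CDS}, concerns K\"ahler cones over compact Sasaki manifolds. Such a cone is the asymptotic cone of a complete expanding soliton, with quadratic decay of the curvature and corresponding decay of its derivatives, if and only if its canonical model is smooth. The soliton is then unique.

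In the program of J.~Song and G.~Tian~\cite{ST,Song} the K\"ahler--Ricci flow performs contractions and flips, and it is expected to leave each singularity along an expanding soliton. The theorem above covers only part of the cones that arise. The base of a flip can have non-isolated singularities, as for Grassmannian flips, and the flipped variety is often singular. Nor is there reason to expect the metric on the cone to be smooth. This leads to the following.

\begin{prob}\label{prob}
Does every K\"ahler cone, with no condition on its singularities, flow out along an expanding soliton on its canonical model? Is the soliton complete when the canonical model is smooth?
\end{prob}

We answer both questions affirmatively. An \emph{affine cone} $(X,V)$ is a normal affine variety with a dilation vector field $V$ coming from a torus action. A \emph{cone potential} is an invariant continuous plurisubharmonic function $\rho$, positive away from the vertex, with $\rho\circ\gamma_s=e^s\rho$. Precise definitions are in Section~\ref{sec:cones}. For the cone over a Sasaki manifold, $\rho=\frac12r^2$ and $V=\frac12r\partial_r$.

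Let $Y$ be a log terminal variety of dimension $n$, with regular locus $Y^\circ$. By an \emph{expanding soliton on $Y$} we mean a smooth solution of \eqref{eq:sol} on $Y^\circ$ such that, near each point of $Y$, the volume form $e^f\omega^n$ is comparable to $|\sigma|^{2/m}$ for a local generator $\sigma$ of $mK_Y$. Then $\omega$ extends to $Y$ as a current with locally bounded potentials. The last condition is vacuous if $Y$ is smooth.

\begin{thm}\label{thm:main}
Let $(X,V)$ be an affine cone and $\pi:Y\to X$ an equivariant projective surjective morphism, where $Y$ is log terminal and $K_Y$ is $\pi$-ample. For every cone potential $\rho$ there is a unique expanding soliton $\omega$ on $Y$ with vector field $V$ such that $f/\rho\to1$ at infinity. It has the following properties.
\begin{enumerate}
\item[(i)] If $Y$ is smooth, then $\omega$ is complete.
\item[(ii)] As $t\to0$, the flow \eqref{eq:flow} converges to $\pi^*dd^c\rho$, with locally uniform convergence of potentials on $Y$.
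\item[(iii)] The convergence is locally smooth over every open subset of $X_{\rm reg}$ over which $\pi$ is an isomorphism and $\rho$ is smooth and strictly plurisubharmonic.
\end{enumerate}
\end{thm}

Note that $\pi$ need not be birational. Thus the theorem is an analogue for solitons of the Aubin--Yau theorem, with ampleness of $K_Y$ as the only positivity hypothesis. The birational case solves Problem~\ref{prob}.

\begin{cor}\label{cor:main}
Let $\rho$ be a cone potential on an affine cone $X$, and let $\pi:Y\to X$ be the canonical model. Then $Y$ carries an expanding soliton whose flow starts from $dd^c\rho$. It is complete if $Y$ is smooth. If $dd^c\rho$ is a K\"ahler metric on $X_{\rm reg}$, the flow converges to it smoothly there.
\end{cor}

Theorem~\ref{thm:blowup} shows that the soliton also models, at the level of potentials, flows without symmetry which start from an asymptotically conical singularity. For isolated cones with a smooth model, much finer descriptions are available in~\cite{GS,CHL}. We do not prove curvature bounds or Gromov--Hausdorff convergence along the singular rays of $X$.

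The proofs in~\cite{Sie,CD} perturb an asymptotically conical background metric in weighted spaces. Here the exceptional set can extend to infinity, and no such background metric is available. The same difficulty for Ricci-flat metrics is the subject of~\cite{CCR,PAC}. We use no model along the singular rays. Instead we truncate $\rho$ to a function $a$ of logarithmic growth, chosen so that the error $a-Va$ in the soliton equation is again plurisubharmonic. This gives twisted soliton equations on one fixed compact manifold. The sign of the twisting makes the second order estimate uniform, and a further convexity property of the truncation gives completeness.

\section{K\"ahler cones}\label{sec:cones}

Let $T$ be a compact torus with Lie algebra $\mathfrak t$ and complexification $T_\C$.

\begin{defn}
An \emph{affine cone} is a normal affine variety $X$ of positive dimension, with an algebraic action of $T_\C$ and a vector field $V$ with $JV\in\mathfrak t$, such that every nonconstant eigenfunction $g\in\C[X]$ of $T$ satisfies
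\[
|g|^2\circ\gamma_s=e^{ws}|g|^2\qquad\text{with }w>0.
\]
We call $w$ the weight of $g$.
\end{defn}

Choose eigenfunctions $z_1,\dots,z_N$, of weights $w_1,\dots,w_N>0$, which generate $\C[X]$. They embed $X$ equivariantly in $\C^N$, and the origin is the \emph{vertex} $o$. We fix this embedding and set
\[
\ell=\log(1+|z|^2).
\]
The functions $e^{-\ell}$ and $V\ell=\sum w_j|z_j|^2/(1+|z|^2)$ extend smoothly to $\PP^N$.

\begin{defn}
A \emph{cone potential} is a continuous $T$-invariant plurisubharmonic function $\rho$ on $X$, positive on $X\setminus\{o\}$, such that $\rho\circ\gamma_s=e^s\rho$.
\end{defn}

One may always take $T$ to be the closure of the flow of $JV$, so no additional symmetry is imposed. By homogeneity a cone potential is proper, and $1+\log^+\rho$ is comparable to $1+\ell$.

We denote by $\rmax$ a regularized maximum of width $\epsilon$. It is smooth, convex and nondecreasing, lies between $\max$ and $\max+\epsilon$, and commutes with adding a constant to all its arguments. It ignores any argument which is at least $2\epsilon$ below the largest. We call a cone potential \emph{elementary} if
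\[
\log\rho=\rmax\big(v_1^{-1}\log|g_1|^2,\dots,v_p^{-1}\log|g_p|^2\big),
\]
where the $g_j$ are eigenfunctions of weights $v_j$ whose only common zero is $o$. Then $\log\rho$ is the restriction of a smooth plurisubharmonic function on a neighborhood of $X\setminus\{o\}$ in $\C^N$.

\begin{lem}\label{lem:dense}
For every cone potential $\rho$ and $\epsilon>0$ there is an elementary cone potential $\rho'$ with $e^{-\epsilon}\rho\le\rho'\le e^\epsilon\rho$.
\end{lem}

\begin{proof}
On a Stein space, the open sublevel sets of a continuous plurisubharmonic function are Stein and Runge~\cite{Nar}. Hence $D=\{\rho\le1\}$ is holomorphically convex in $X$, and so it is polynomially convex.

Let $\rho(x)=e^\epsilon$, and choose a polynomial $G$ with $|G(x)|>1\ge\sup_D|G|$. The number of $T$-weight components of $G^j$ grows polynomially in $j$. Each is obtained by averaging over $T$ against a character, so it is bounded by $1$ on $D$. For large $j$ one component $g$ therefore has $|g(x)|>1$. It is nonconstant, of weight $v$ say. By homogeneity $|g|^{2/v}\le\rho$ on $X$, while $|g|^{2/v}>e^{-\epsilon}\rho$ near $x$. Cover the compact set $\{\rho=e^\epsilon\}$ by finitely many such neighborhoods and take the regularized maximum.
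\end{proof}

\section{Canonical models}\label{sec:models}

Let $\tilde X\to X$ be an equivariant resolution. The ring $\bigoplus_mH^0(\tilde X,mK_{\tilde X})$ is finitely generated over $\C[X]$ by~\cite{BCHM}, and its Proj is the \emph{canonical model} of $X$. It has canonical singularities and relatively ample canonical class, it is isomorphic to $X$ over $X_{\rm reg}$, and $T_\C$ acts on it. So Corollary~\ref{cor:main} is a special case of Theorem~\ref{thm:main}. From now on $\pi:Y\to X$ is as in that theorem, and functions on $X$ are regarded as functions on $Y$.

\subsection{The scalar equation}

For a suitable $m$, there are eigensections $\sigma_0,\dots,\sigma_{N'}$ which generate $mK_Y$ and give a closed equivariant embedding $Y\subset\C^N\times\PP^{N'}$. On $Y^\circ$ define
\[
\mu=\Big(\sum|\sigma_j|^2\Big)^{1/m},\qquad \chi=dd^c\log\mu,\qquad h=\frac{\Lie_V\mu}{\mu}.
\]
Here $\mu$ is an invariant volume form, $m\chi$ is the pull-back of the Fubini--Study form, and $h$ is the pull-back of a smooth function on $\PP^{N'}$. In particular $\chi\ge0$ and $h$ is bounded.

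A function $u\in C^\infty(Y^\circ)$ is \emph{admissible} if $\omega_u:=\chi+dd^cu\ge0$ and $u$ is bounded on $Y^\circ\cap D$ for every compact $D\subset Y$. We set
\[
\M(u)=\log\frac{\omega_u^n}{\mu}-u+Vu+h.
\]
This operator is concave in $u$. We also define
\[
u^s=u\circ\gamma_s+\log\frac{\gamma_s^*\mu}{\mu},
\]
so that $e^{u^s}\mu=\gamma_s^*(e^u\mu)$. Then $\M(u^s)=\M(u)\circ\gamma_s$ and $|u^s-u\circ\gamma_s|\le C|s|$.

Suppose that $u$ is $T$-invariant and $\omega_u>0$, and put $f=h+Vu$. If $e^\phi$ is the local density of $e^u\mu$, invariance under $JV$ gives $f=2(V^j\phi_j+\partial_jV^j)$. Hence
\begin{equation}\label{eq:ham}
\partial_{\bar k}f=2V^jg_{j\bar k},\qquad \Lie_V\omega_u=dd^cf,\qquad Vf=|\partial f|^2\ge0.
\end{equation}
Since $\partial_su^s=f\circ\gamma_s$, the function $u^s$ is convex in $s$, and
\begin{equation}\label{eq:convex}
\frac{u-u^{-s}}{s}\le f\le\frac{u^s-u}{s},\qquad s>0.
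\end{equation}

For a K\"ahler form $\omega$ we write $\Delta=\tr_\omega dd^c$ and $L=\Delta+V$.

\begin{lem}\label{lem:scalar}
An invariant admissible solution of $\M(u)=0$ defines an expanding soliton $\omega_u$ on $Y$, with $f=h+Vu$. Conversely, every expanding soliton on $Y$ with vector field $V$ equals $\omega_u$ for an admissible solution of $\M(u)=0$, with $f=h+Vu$ up to a constant. In both cases $f/\rho\to1$ if and only if $u/\rho\to1$.
\end{lem}

\begin{proof}
The equation says that $e^f\omega_u^n=e^u\mu$. Applying $dd^c\log$ and using \eqref{eq:ham} gives \eqref{eq:sol}.

Conversely, on a soliton $Lf-f$ is constant by the Bianchi identity, so we may assume $Lf=f$. Define $u$ by $e^u\mu=e^f\omega^n$. Then $u$ is admissible and $\omega=\omega_u$. Applying $\Lie_V$ gives $h+Vu=Lf=f$, so $\M(u)=0$. Note that \eqref{eq:convex} holds in this case also.

If $u/\rho\to1$, divide \eqref{eq:convex} by $\rho$, go to infinity, and then let $s\to0$. If $f/\rho\to1$, integrate $Vu=f-h$ along the flow, starting from the compact set $\{\rho=1\}$.
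\end{proof}

\subsection{A compactification}

Let $\bar Y$ be the closure of $Y$ in $\PP^N\times\PP^{N'}$. Take an equivariant resolution $Z\to\bar Y$, by blow-ups with centers outside $Y^\circ$, such that $Z\setminus Y^\circ=\bigcup E_i$ is a simple normal crossing divisor. The form $\alpha=\chi+dd^c\ell$ is smooth and semipositive on $Z$.

There is an effective divisor supported on $\bigcup E_i$ whose negative is relatively ample. Hence $[\alpha]-2\pi\sum\epsilon_i[E_i]$ is a K\"ahler class for suitable $\epsilon_i>0$. Let $\zeta_i$ be a defining section of $E_i$. We can choose invariant Hermitian metrics with $|\zeta_i|\le1$ such that
\[
\theta=\alpha+dd^c\lambda,\qquad\lambda=\sum\epsilon_i\log|\zeta_i|^2,
\]
extends from $Y^\circ$ to a K\"ahler form on $Z$. Thus $\theta=\omega_{u_0}$, where $u_0=\ell+\lambda$. As $V$ is tangent to $E_i$, the function $V\log|\zeta_i|^2$ is smooth on $Z$. So is $h_\theta=h+Vu_0$.

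The $\sigma_j$ are rational pluricanonical forms which define a morphism on $Z$. So $\mu$ is a smooth positive volume form multiplied by powers of the $|\zeta_i|^2$. For a divisor over $Y$ the exponent is its discrepancy, which exceeds $-1$. The function $e^{-\ell}$ vanishes along all the other divisors. We can therefore fix $k>0$ with
\[
e^{-k\ell}\mu=\prod|\zeta_i|^{2d_i}\,dV,\qquad d_i>-1,
\]
where $dV$ is a smooth invariant volume form on $Z$. For $0\le\delta\le1$ put
\[
\psi_\delta^\pm=\sum\max(\pm d_i,0)\log(|\zeta_i|^2+\delta),\qquad \mu_\delta=e^{\psi_\delta^+-\psi_\delta^-}dV.
\]
Uniformly in $\delta$, we have
\begin{equation}\label{eq:psi}
\psi_\delta^\pm\le C,\qquad dd^c\psi_\delta^\pm\ge-C\theta,\qquad |V\psi_\delta^\pm|+|VV\psi_\delta^\pm|\le C.
\end{equation}

We use the following theorem of P.~Eyssidieux, V.~Guedj and A.~Zeriahi~\cite{EGZ}; for the regularity see also~\cite[Appendix B]{BBEGZ}. Let $\alpha$ be a closed semipositive $(1,1)$-form of positive volume on a compact K\"ahler manifold, and let $\psi$ be quasi-plurisubharmonic with $e^{-\psi}\in L^p$ for some $p>1$. Then there is a unique bounded $\alpha$-plurisubharmonic function $\varphi_1$ with $\sup\varphi_1=0$ and
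\[
(\alpha+dd^c\varphi_1)^n=c\,e^{-\psi}dV,
\]
where $c>0$ is the normalizing constant. It is smooth on the part of the ample locus of $\alpha$ where $\psi$ is smooth.

We apply this to $\psi=\psi_0^-$. The solution is invariant by uniqueness, and smooth on $Y^\circ$. The function $u_1=\ell+\varphi_1$ is admissible and satisfies
\begin{equation}\label{eq:u1}
\omega_{u_1}^n\ge C^{-1}\mu_\delta\quad(0\le\delta\le1),\qquad \ell-C\le u_1\le\ell,\qquad |Vu_1|\le C.
\end{equation}
The last bound follows from \eqref{eq:convex}, because $|u_1^{\pm1}-u_1|\le C$. Finally set $u_2=\frac12(u_0+u_1)$. It tends to $-\infty$ at the singular locus of $Y$, and
\begin{equation}\label{eq:u2}
\omega_{u_2}^n\ge C^{-1}e^{-k\ell}\mu,\qquad u_2\le\ell,\qquad\M(u_2)\ge-(k+1)\ell-C.
\end{equation}

\begin{lem}\label{lem:comp}
Let $w,u$ be admissible, with $\M(w)\ge-P\ge\M(u)$ for some function $P\ge0$. If $w\le u$ outside a compact subset of $Y$, then $w\le u$ on $Y^\circ$.
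\end{lem}

\begin{proof}
Choose $c$ so that $w\le u$ on $\{\ell\ge c\}$. Set $w_\epsilon=(1-\epsilon)w+\epsilon u_2$. On $\{\ell\le c\}$, concavity and \eqref{eq:u2} give $\M(w_\epsilon)\ge-P-C\epsilon$, and $w_\epsilon-u$ attains its maximum at a point of $Y^\circ$.

If this point lies on $\{\ell=c\}$, the maximum is at most $C\epsilon$. Otherwise we have $\omega_{w_\epsilon}\le\omega_u$ and $Vw_\epsilon=Vu$ there, so that
\[
w_\epsilon-u\le\M(u)-\M(w_\epsilon)\le C\epsilon.
\]
Now let $\epsilon\to0$.
\end{proof}

\section{Approximate metrics}\label{sec:approx}

In this section $\rho$ is elementary. We make it smooth across the vertex by composing with a convex function, as in~\cite[\S4]{vC}. Fix a smooth convex $\nu$ with $\nu(x)=0$ for $x\le-1$ and $\nu(x)=x$ for $x\ge1$, and set
\[
\tau=\nu(\log\rho).
\]
This function is smooth, plurisubharmonic and nonnegative. Moreover $0\le V\tau\le1$, and $V\tau=1$ where $\log\rho\ge1$. Choose a constant $C_\rho$ and a positive integer $\kappa$ with
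\begin{equation}\label{eq:Crho}
\ell\le C_\rho(1+\tau),\qquad \tau\le\tfrac12\kappa\ell+C.
\end{equation}

For $R\ge1$ define functions of a real variable by
\[
a_R(x)=R\log(1+e^x/R),\qquad b_R=a_R-a_R'.
\]
One computes
\begin{equation}\label{eq:ab}
a_R'=\frac{e^x}{1+e^x/R},\qquad a_R''=\frac{e^x}{(1+e^x/R)^2},\qquad b_R'=\frac{Re^{2x}}{(R+e^x)^2},\qquad 0\le b_R''\le2b_R'.
\end{equation}
So $a_R$ and $b_R$ are positive, convex and increasing, and the same is true of $a_R-a_B$ for $R>B$. As $R\to\infty$, we have $a_R\to e^x$ and $b_R\to0$, locally with all derivatives.

To obtain data which are smooth on $Z$ we modify $\tau$ far out. Using a regularized maximum of width $1$, put
\[
\tau_R=\rmax(\tau,\kappa\ell-j),\qquad P_R=b_R(\tau_R).
\]
Here $j=j(R)>0$ is so large that $\log\rho\ge R$ and $R(\kappa\ell+1)\le e^{\tau/2}$ on the set $\{\kappa\ell\ge j-2\}$. Outside this set $\tau_R=\tau$.

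\begin{lem}\label{lem:P}
The function $P_R$ is invariant, nonnegative and plurisubharmonic, and $P_R\to0$ in $C^\infty_{\rm loc}(Y^\circ)$ as $R\to\infty$. The function $P_R-R\kappa\ell$ extends smoothly to $Z$. There is a constant $\Lambda$, independent of $R$, such that
\[
0\le P_R-b_R(\tau)\le e^{\tau/2},\qquad VP_R\ge0,\qquad VVP_R\le\Lambda(VP_R+1).
\]
\end{lem}

\begin{proof}
The first sentence follows from \eqref{eq:ab}. Outside a compact set $\tau_R=\kappa\ell-j$, and $b_R(x)-Rx$ is a smooth function of $e^{-x}\in[0,\infty)$. This gives the extension. The first inequality follows from $0\le b_R'\le R$ and the choice of $j$.

The functions $V\tau_R\ge0$ and $VV\tau_R$ are bounded independently of $R$. Hence
\[
VP_R=b_R'(\tau_R)V\tau_R\ge0,\qquad VVP_R\le Cb_R'(\tau_R).
\]
Where $\log\rho\ge1$, the function $V\tau_R$ is a convex combination of $1$ and $\kappa V\ell$, so it has a uniform positive lower bound. Where $\log\rho\le1$ we have $b_R'(\tau_R)\le e^2$. The last inequality follows.
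\end{proof}

\begin{lem}\label{lem:barrier}
There are constants $B,B',B''$ such that, for all $R\ge2B$, the functions
\[
\underline u_R=a_R(\tau)-a_B(\tau)+u_1-B',\qquad \overline u_R=a_R(\tau)+B''e^{\tau/2}
\]
are admissible and satisfy $\M(\underline u_R)\ge-P_R\ge\M(\overline u_R)$. Furthermore
\begin{equation}\label{eq:lower}
\underline u_R\ge(k+2)\ell-C.
\end{equation}
The constants $B$, $B'$ and $C$ depend on $\rho$ only through $C_\rho$.
\end{lem}

\begin{proof}
The function $a_R(\tau)-a_B(\tau)$ is plurisubharmonic, and $a_R'(\tau)(1-V\tau)\le e$. So \eqref{eq:u1} gives
\[
\M(\underline u_R)\ge-b_R(\tau)+b_B(\tau)-(k+1)\ell+B'-C.
\]
Now $b_B(\tau)\ge B\tau-B\log B-B$. Take $B\ge1+(k+1)C_\rho$, and then $B'$ large. We get $\M(\underline u_R)\ge-b_R(\tau)\ge-P_R$. Also
\[
a_R(\tau)-a_B(\tau)\ge a_{2B}(\tau)-a_B(\tau)\ge B\tau-C,
\]
which proves \eqref{eq:lower}.

For the upper barrier we claim that
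\begin{equation}\label{eq:poly}
(\chi+dd^ce^\tau)^n\le Ce^{C\tau}\mu.
\end{equation}
Near a point of $Y$, the form $\chi+dd^ce^\tau$ is dominated by $\sum i\,dg_p\wedge d\bar g_p$ for some holomorphic functions $g_p$. By normality, the $m$-th power of a wedge product of $n$ of the $dg_p$ is a local section of $mK_Y$. This proves \eqref{eq:poly} on the compact set $\{\tau\le2\}$. Every other point is $\gamma_s(y)$ with $\tau(y)=2$ and $s=\tau-2$. At $y$ we have
\[
\gamma_s^*(\chi+dd^ce^\tau)\le e^{Cs}(\chi+dd^ce^\tau),\qquad\gamma_s^*\mu\ge e^{-Cs}\mu,
\]
and the claim follows.

Both $dd^ca_R(\tau)$ and $dd^ce^{\tau/2}$ are nonnegative and at most $dd^ce^\tau$. Using $V\tau\le1$, Lemma~\ref{lem:P} and \eqref{eq:poly}, we obtain
\[
\M(\overline u_R)+P_R\le C+C\tau+n\log(1+B'')-(\tfrac12B''-1)e^{\tau/2}.
\]
This is negative for large $B''$.
\end{proof}

\section{Monge--Amp\`ere equation}\label{sec:MA}

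We begin with a differential inequality.

\begin{lem}\label{lem:AY}
Let $\omega$ be a K\"ahler form on an open subset of $Z$ with $\Ric(\omega)\le\Lie_V\omega+\eta$, where $\eta\ge0$. Then
\[
L\log\tr_\theta\omega\ge-C-C\tr_\omega\theta-\tr_\omega\eta,
\]
where $C$ depends only on $\theta$ and $V$.
\end{lem}

\begin{proof}
The Aubin--Yau inequality, in the form given in~\cite[Appendix B]{BBEGZ}, is
\[
\Delta\log\tr_\theta\omega\ge-\frac{\tr_\theta\Ric(\omega)}{\tr_\theta\omega}-C\tr_\omega\theta.
\]
Combine it with $V\tr_\theta\omega\ge\tr_\theta\Lie_V\omega-C\tr_\theta\omega$ and $\tr_\theta\eta\le(\tr_\theta\omega)(\tr_\omega\eta)$.
\end{proof}

Our equations have the local form $\det\phi_{j\bar k}=\exp(\phi-V\phi+F)$, with $F$ smooth. Local bounds on $|\phi|$, $|V\phi|$ and the Euclidean Laplacian of $\phi$ imply interior bounds on all derivatives. Indeed, the equation is then uniformly elliptic and its right side is bounded in $C^\beta$ for $\beta<1$. The interior $C^{2,\beta}$ estimate of~\cite{Wang} applies, followed by the Schauder estimates. We refer to this as \emph{local regularity}.

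\begin{prop}\label{prop:R}
Let $\rho$ be elementary. For all large $R$ there is an invariant admissible solution $u$ of $\M(u)=-P_R$ with $\underline u_R\le u\le\overline u_R$. With $\omega=\omega_u$ and $f=h+Vu$, it satisfies
\begin{gather}
\log\tr_\theta\omega\le Au-C\lambda+C,\label{eq:C2}\\
Vf\le\Lambda f+\Lambda'.\label{eq:grad}
\end{gather}
The constants are independent of $R$, and $A,C$ depend on $\rho$ only through $C_\rho$.
\end{prop}

\begin{proof}
Write $P=P_R$, $Q=P-R\kappa\ell$ and $q=R\kappa-k$. We take $R$ so large that $q\ge k+2$ and $q>\frac12R\kappa+1$. For $0<\delta\le1$ the form $\beta_\delta=\chi+q\,dd^c\ell+\delta\theta$ is K\"ahler on $Z$. We consider the following equation for an invariant function $\varphi\in C^\infty(Z)$:
\begin{equation}\label{eq:delta}
\omega^n=e^{\varphi-f-Q}\mu_\delta,\qquad \omega=\beta_\delta+dd^c\varphi,\qquad f=h+qV\ell+\delta h_\theta+V\varphi.
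\end{equation}
The identities \eqref{eq:ham} hold for this pair $(\omega,f)$. Put $u=q\ell+\varphi$. For $\delta=0$, equation \eqref{eq:delta} becomes $\M(u)=-P$.

\emph{Step 1. Solvability for $\delta>0$.}
The equation has the form $\omega^n=e^{\varphi-V\varphi+F}\beta_\delta^n$. Replace $F$ by $tF$, with $0\le t\le1$. The linearization $L-1$ is invertible on invariant functions, and the maximum principle gives $|\varphi|\le\sup|F|$.

As in~\cite{Zhu}, $V\varphi$ is bounded a priori. Indeed, by \eqref{eq:ham} the extrema of $f$ occur at zeros of $V$, where $V\varphi=0$. So $|f|$ and $|V\varphi|$ are at most a constant $C_R$ independent of $t$ and $\delta$.

Along the path $\Ric(\omega)\le\Lie_V\omega+C\theta$. Lemma~\ref{lem:AY}, applied at the maximum of $\log\tr_\theta\omega-A'\varphi$ with $A'$ large, bounds $\tr_\theta\omega$ in the usual way. These constants may depend on $R$ and $\delta$. Local regularity closes the continuity method.

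\emph{Step 2. A bound on $\varphi$ independent of $\delta$.}
Integrating \eqref{eq:delta} gives $\int e^\varphi\mu_\delta\le C_R$. Since $\varphi$ is $C_R\theta$-plurisubharmonic, $\varphi-\sup\varphi$ is bounded in $L^1$. Jensen's inequality on a fixed ball in $Y^\circ$ then gives $\sup\varphi\le C_R$.

Next let $\epsilon>0$ be so small that $\delta\theta+\epsilon\,dd^c\lambda\ge0$ on $Y^\circ$. The function $\varphi-\varphi_1-\epsilon\lambda$ attains its minimum in $Y^\circ$. There $\omega\ge\omega_{u_1}$, so \eqref{eq:u1} and \eqref{eq:delta} give $\varphi\ge-C_R$ at that point. As $\varphi_1,\lambda\le0$, we get $\varphi\ge\varphi_1+\epsilon\lambda-C_R$ everywhere. Letting $\epsilon\to0$ shows that $|\varphi|\le C_R$.

\emph{Step 3. The second order estimate.}
In this step the constants are independent of $\delta$, $R$ and $\rho$. We use the pole $\lambda$ as in~\cite{Tsu}, and absorb the singular terms as in~\cite{Paun}. On $Y^\circ$, equation \eqref{eq:delta} gives
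\[
\Ric(\omega)=\Lie_V\omega-\omega+\chi+\delta\theta-k\,dd^c\ell+\Ric(dV)+dd^c(P+\psi_\delta^--\psi_\delta^+).
\]
By \eqref{eq:psi}, Lemma~\ref{lem:AY} applies with $\eta=C\theta+dd^c(P+\psi_\delta^-)$. Since $VP\ge0$, we obtain
\[
L\big(\log\tr_\theta\omega+P+\psi_\delta^-\big)\ge-C_1-C_1\tr_\omega\theta,\qquad C_1\ge1.
\]
We also have
\[
L(u-u_0)=n-(1+\delta)\tr_\omega\theta+f-(1+\delta)h_\theta.
\]
Set $A=C_1+1$ and
\[
H=\log\tr_\theta\omega+P+\psi_\delta^--A(u-u_0).
\]
Up to a bounded function, $H$ equals $(q+k-A(q-1))\ell+A\lambda$. The coefficient of $\ell$ is nonpositive, so $H$ attains its maximum in $Y^\circ$. At that point $\tr_\omega\theta\le C+Af$. Therefore, at that point,
\begin{align*}
\log\tr_\theta\omega&\le(n-1)\log\tr_\omega\theta+\log\frac{\omega^n}{\theta^n}+C\\
&\le(n-1)\log(C+Af)-f+u+k\ell-P-\psi_\delta^-+C.
\end{align*}
The expression $(n-1)\log(C+Af)-f$ is bounded above on the range $C+Af>0$. Also $A+k\le(A-1)(k+2)$. We conclude that
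\begin{equation}\label{eq:H}
\sup H\le C+\sup_{Y^\circ}\Big[(A-1)\big((k+2)\ell-u\big)+A\lambda\Big].
\end{equation}

\emph{Step 4. The gradient of $f$.}
Applying $\Lie_V$ to \eqref{eq:delta} gives
\[
Lf=f-VP+e_\delta,\qquad e_\delta=kV\ell-h-\delta h_\theta+\frac{\Lie_V\mu_\delta}{\mu_\delta}.
\]
All terms are smooth on $Z$. By \eqref{eq:psi}, $e_\delta$ and $Ve_\delta$ are bounded independently of $\delta$ and $R$. Since $\Lie_V\omega=dd^cf$, we have $V\Delta f=\Delta Vf-|dd^cf|^2$. Differentiating again therefore yields
\begin{equation}\label{eq:Boch}
L(Vf)=|dd^cf|^2+Vf-VVP+Ve_\delta.
\end{equation}
By Lemma~\ref{lem:P},
\[
L(Vf-\Lambda f)\ge Vf-\Lambda f-\Lambda',
\]
with $\Lambda'$ independent of $\delta$ and $R$. The maximum principle on $Z$ gives \eqref{eq:grad}.

\emph{Step 5. The limit $\delta\to0$.}
Fix $R$. By Step 2, the bracket in \eqref{eq:H} is at most $C_R+A\lambda$. So $\tr_\theta\omega$ is bounded on compact subsets of $Y^\circ$, uniformly in $\delta$. By local regularity a subsequence converges in $C^\infty_{\rm loc}(Y^\circ)$. The limit is an invariant admissible solution $u$ of $\M(u)=-P$, with $u-q\ell$ bounded, and it satisfies \eqref{eq:grad}.

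By \eqref{eq:Crho} and the choice of $q$, we have $\underline u_R\le u\le\overline u_R$ outside a compact set. Lemmas~\ref{lem:comp} and~\ref{lem:barrier} give these inequalities everywhere.

The bracket in \eqref{eq:H} tends to $-\infty$ along $\bigcup E_i$, uniformly in $\delta$. Hence its supremum converges to the corresponding supremum for the limit $u$. By \eqref{eq:lower}, that supremum is bounded in terms of $C_\rho$ alone. Since $P\ge0$, $\ell\ge0$ and $\psi_\delta^-\ge C\lambda$, estimate \eqref{eq:C2} follows.
\end{proof}

\begin{prop}\label{prop:exist}
For every cone potential $\rho$ there is a unique admissible solution of $\M(u)=0$ with $u/\rho\to1$. It is invariant and satisfies \eqref{eq:C2}. If $Y$ is smooth, then
\begin{equation}\label{eq:sharp}
|\partial f|^2\le f+n,
\end{equation}
and $\omega_u$ is complete.
\end{prop}

\begin{proof}
Let $u,u'$ be two such solutions. For $s>0$ the function $u^s$ is a solution with $u^s/\rho\to e^s$. Lemma~\ref{lem:comp} gives $u'\le u^s$. Letting $s\to0$ and exchanging $u$ and $u'$ proves uniqueness.

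Suppose first that $\rho$ is elementary. The solutions of Proposition~\ref{prop:R} are bounded on compact subsets of $Y$, uniformly in $R$. By \eqref{eq:convex}, so are the functions $f$. Estimate \eqref{eq:C2} and local regularity give a subsequential limit $u$ as $R\to\infty$. It solves $\M(u)=0$ and satisfies \eqref{eq:C2}, \eqref{eq:grad} and
\[
e^\tau-C(1+\tau)\le u\le e^\tau+B''e^{\tau/2}.
\]
Thus $u/\rho\to1$, and $f/\rho\to1$ by Lemma~\ref{lem:scalar}.

We prove \eqref{eq:sharp} in this case, assuming $Y$ smooth. We now have $Lf=f$. Put $w=Vf-f=-\Delta f$. The computation leading to \eqref{eq:Boch} gives
\[
Lw=w+|dd^cf|^2\ge w+\frac{w^2}{n}.
\]
Suppose $w(y)>0$. Since $f$ is proper and bounded below, \eqref{eq:grad} shows that $w-\epsilon f^2$ attains a positive maximum for small $\epsilon>0$. At the maximum point $\epsilon f^2\le w$, and
\[
w+\frac{w^2}{n}\le\epsilon L(f^2)=2\epsilon f^2+2\epsilon(w+f)\le2w+2\epsilon w+2\sqrt{\epsilon w}.
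\]
So $w\le n+o(1)$ there as $\epsilon\to0$. Hence $w(y)\le n$, which is \eqref{eq:sharp}.

For general $\rho$, Lemma~\ref{lem:dense} provides elementary potentials $\rho_j$ with $|\log(\rho_j/\rho)|\le\epsilon_j\to0$. One constant $C_\rho$ serves for all of them. Let $v_j$ be the corresponding solutions. By Lemma~\ref{lem:comp},
\begin{equation}\label{eq:sandwich}
v_i^{-s}\le v_j\le v_i^{s}\qquad\text{whenever }s>\epsilon_i+\epsilon_j.
\end{equation}
Fixing $i$, we see that the $v_j$ are uniformly bounded on compact subsets of $Y$. They satisfy \eqref{eq:C2} with uniform constants. As before, a subsequence converges to an invariant admissible solution $u$. Passing to the limit in \eqref{eq:sandwich} gives $v_i^{-s}\le u\le v_i^s$ for every $i$ and every $s>\epsilon_i$. Hence $u/\rho\to1$.

If $Y$ is smooth, \eqref{eq:sharp} passes to the limit. Then $\sqrt{f+n+1}$ is a proper function with bounded gradient, so the metric is complete.
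\end{proof}

Together with Lemma~\ref{lem:scalar}, this proves existence, uniqueness and part (i) of Theorem~\ref{thm:main}.

\section{K\"ahler--Ricci flow}\label{sec:flow}

\subsection{Convergence to the cone}

Let $u$ be the solution of Proposition~\ref{prop:exist}, and set
\[
U_t=t\,u^{-\log t}+nt(\log t-1).
\]
Then $\omega(t)=t\chi+dd^cU_t$, and $U_t$ solves
\begin{equation}\label{eq:pflow}
\partial_tU_t=\log\frac{(t\chi+dd^cU_t)^n}{\mu}.
\end{equation}
For every $\epsilon>0$ we have $|u-\rho|\le\epsilon\rho+C_\epsilon$. It follows that
\[
|U_t-\rho|\le\epsilon\rho+C_\epsilon t+Ct(1+|\log t|).
\]
This proves part (ii) of Theorem~\ref{thm:main}.

For part (iii) we use a local statement. Let $\omega_0=dd^c|z|^2$ on $\C^n$.

\begin{lem}\label{lem:local}
Let $D\subset\C^n$ be open. Let $w$ be continuous on $D\times[0,1]$ and smooth for $t>0$, with $\omega=dd^cw>0$ and $\partial_tw=\log\det w_{j\bar k}$. Assume that $\rho=w(\cdot,0)$ is smooth and strictly plurisubharmonic, and that
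\begin{equation}\label{eq:crude}
t\log\tr_{\omega_0}\omega\le C_0,\qquad t\log\tr_\omega\omega_0\le C_0.
\end{equation}
Then $w(\cdot,t)\to\rho$ in $C^\infty_{\rm loc}(D)$ as $t\to0$.
\end{lem}

\begin{proof}
Near a given point, $dd^c\rho$ agrees with a K\"ahler metric on a complex torus. Running the flow on the torus and shrinking $D$, we obtain a solution $w'$ with initial value $\rho$ which is smooth up to $t=0$. For small $t$ we have $dd^cw'\ge2c\,\omega_0$ with $c>0$. We work on balls $B_r(x)\Subset D$, where $r\le1$ is fixed and $x$ varies in a compact set.

Let $p\ge1$ be an integer, and put
\[
\beta=\epsilon\big(|z-x|^2+npt/c\big)^p.
\]
Then $0\le dd^c\beta\le\frac cn(\partial_t\beta)\,\omega_0$. For small $\epsilon$ and $t$ we also have $dd^c\beta\le c\,\omega_0$. Thus $w'+\beta$ is a supersolution and $w'-\beta$ is a subsolution. By continuity, $|w-w'|\le\epsilon r^{2p}$ on $\partial B_r(x)$ for small $t$. The maximum principle gives
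\begin{equation}\label{eq:flat}
|w-w'|(x,t)\le C_pt^p.
\end{equation}
In particular $|w-\rho|\le Ct$ locally.

Let $S$ be either of the traces in \eqref{eq:crude}. Because $\omega_0$ is flat, the parabolic Aubin--Yau and Schwarz inequalities~\cite{SW} read $(\partial_t-\Delta)\log S\le0$. For $t\ge t_1>0$ and $A\ge1$ set
\[
H=(t-t_1)\log S-A\big(w-\rho+c|z-x|^2\big).
\]
If $\nu_1,\dots,\nu_n$ are the eigenvalues of $\omega$, then
\[
(\partial_t-\Delta)H\le\log n+An+\sum_j\Big(|\log\nu_j|-A\log\nu_j-\frac{Ac}{\nu_j}\Big)\le C.
\]
Take $A\ge2C_0/(cr^2)$, where we may assume $C_0\ge0$. Then $H\le0$ on $\partial B_r(x)$ for small $t$, and $H\le Ct_1$ at time $t_1$. Hence $H\le Ct$. Evaluating at $x$ and letting $t_1\to0$ gives $\log S\le C$.

So $\omega$ is locally uniformly equivalent to $\omega_0$. The interior estimates of~\cite{ShW}, applied on $[t/2,t]$, bound the $j$-th derivatives of $\omega$ by $C_jt^{-j/2}$. Thus every spatial derivative of $w-w'$ is locally bounded by a power of $1/t$. Interpolating with \eqref{eq:flat} shows that $w-w'\to0$ with all derivatives.
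\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Take a coordinate ball $D$ which is relatively compact in the given open set, and write $\mu=e^G\omega_0^n$ on it. Then $w=U_t+tG$ solves $\partial_tw=\log\det w_{j\bar k}$, and $dd^cw=\omega(t)$. We only have to check \eqref{eq:crude}.

Let $s=-\log t\ge0$. On $D$ we have
\[
|\lambda\circ\gamma_s|\le C(1+s),\qquad\gamma_s^*\theta\le e^{Cs}\theta,\qquad(|u|+|f|)\circ\gamma_s\le C/t.
\]
So \eqref{eq:C2} gives the first inequality in \eqref{eq:crude}. The identity $\omega(t)^n=t^n\gamma_s^*(e^{u-f}\mu)$ gives $t|\log\det w_{j\bar k}|\le C$, and the second inequality follows.
\end{proof}

\subsection{Blow-up limits}

The flow in the next theorem is defined only near the fiber over the vertex, and it need not be invariant.

\begin{thm}\label{thm:blowup}
Let $W_t$ be a bounded smooth solution of \eqref{eq:pflow} on $(Y^\circ\cap\{\rho<1\})\times(0,t_0]$, with $\tilde\omega(t)=t\chi+dd^cW_t>0$. Suppose that $W_t$ converges uniformly, as $t\to0$, to the pull-back of a function $W_0$ on $X$ with $W_0=(1+o(1))\rho$ at the vertex. Then the rescaled flows
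\[
e^s\gamma_{-s}^*\,\tilde\omega(e^{-s}t)
\]
converge to $\omega(t)$ as $s\to\infty$, with uniform convergence of potentials on compact subsets of $Y\times(0,\infty)$.
\end{thm}

\begin{proof}
Fix $\epsilon>0$, and let $U_t^\pm$ be the flows associated with the solutions $u^{\pm\epsilon}$. They converge locally uniformly to $e^{\pm\epsilon}\rho$ as $t\to0$. Choose $0<c<1$ so that $e^{-\epsilon/2}\rho\le W_0\le e^{\epsilon/2}\rho$ on $\{\rho\le c\}$. For some $t_2>0$ we then have
\begin{equation}\label{eq:between}
U_t^-\le W_t\le U_t^+
\end{equation}
on $\{\rho=c\}$ for $t\le t_2$. We claim that the same holds on $\{\rho\le c\}$.

By \eqref{eq:u2}, the function $\Psi_t=tu_2+nt(\log t-1)-Ct$ is a strict subsolution of \eqref{eq:pflow} on this set when $C$ is large. By concavity, so is $(1-\eta)W_t+\eta\Psi_t$ for $0<\eta<1$. For $t\ge t_1>0$ it tends uniformly to $-\infty$ at the singular locus. Apply the maximum principle on $[t_1,t_2]$ to its difference with $U_t^+$. Letting $t_1\to0$ and $\eta\to0$ gives $W_t\le U_t^+$. The other inequality follows by perturbing $U_t^-$ in the same way.

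The potential of the rescaled flow is
\[
e^sW_{e^{-s}t}\circ\gamma_{-s}+t\log\frac{\gamma_{-s}^*\mu}{\mu}+nst.
\]
This operation preserves inequalities and fixes $U_t^\pm$. Hence the rescaled potentials satisfy \eqref{eq:between} on any given compact set once $s$ is large. Since $f$ is locally bounded, $U_t^\pm\to U_t$ locally uniformly as $\epsilon\to0$.
\end{proof}

\section{Examples}

\subsection{Determinantal cones and Grassmannian flips}

Let $1\le d<p<q$, and let $X$ be the variety of $p\times q$ matrices of rank at most $d$. Let $Y$ be the total space of $\mathcal S^{\oplus q}$, where $\mathcal S$ is the tautological bundle on the Grassmannian $\mathrm{Gr}(d,p)$. Then $Y\to X$ is a resolution, and $K_Y$ is the pull-back of $\mathcal O(q-p)$. So $Y$ is the canonical model. It is the flipped side of the Grassmannian flip.

Corollary~\ref{cor:main} gives a complete expanding soliton on $Y$ for every cone potential, for instance for the restriction of the Euclidean one. When $d=1$ the singularity is isolated, and smooth cone metrics are covered by~\cite{CD}. When $d\ge2$, the cone is singular along all matrices of rank less than $d$, and the exceptional set is noncompact. These solitons therefore lie outside the class described in~\cite{CDS}.

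\subsection{Toric cones}

Let $X$ be the affine toric variety of a strongly convex rational cone $\sigma\subset\R^n$ of dimension $n$. Its canonical model $Y$ is given by the fan over the bounded faces of the convex hull of $(\sigma\cap\Z^n)\setminus\{0\}$; see~\cite{Reid}. Every vector in the interior of $\sigma$, rational or not, defines a dilation field $V$.

Each cone potential for such a field gives an expanding soliton on $Y$, invariant under the torus if the potential is. The soliton is complete when the cone over each bounded facet is generated by a basis of $\Z^n$. No condition is imposed on the proper faces of $\sigma$.

\subsection{Line bundles}

Let $B$ be a projective manifold, and let $\mathcal A$ be a semiample line bundle on $B$ with $K_B\otimes\mathcal A$ ample. The total space $Y$ of $\mathcal A^{-1}$ is projective over
\[
X=\operatorname{Spec}\bigoplus_{j\ge0}H^0(B,\mathcal A^j),
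\]
and $K_Y$ is the pull-back of $K_B\otimes\mathcal A$. By Theorem~\ref{thm:main}, $Y$ carries complete expanding solitons. The case of ample $\mathcal A$ is due to~\cite{CD}. If $\mathcal A$ is not big, then $\dim X<\dim Y$, and the flow starts from a cone of lower dimension.

\subsection{Nonsmooth cone metrics}

Take $X=Y=\C^n$ and $\rho=\|z\|^2$, where $\|\cdot\|$ is any complex norm. We obtain a smooth complete expanding soliton on $\C^n$ for each norm. For $\|z\|=\max|z_j|$ and $n\ge2$, the initial form $dd^c\rho$ has rank one on an open dense set.

\end{document}
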